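\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Gluing and Characteristic Sets of Weierstrass Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H55; Secondary 20M14, 14H30, 05B35}
\keywords{Weierstrass semigroup, numerical semigroup, semigroup gluing,
twisted gluing, characteristic set, Hurwitz's problem}

\begin{abstract}
We show that whether a numerical semigroup is a Weierstrass semigroup
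depends on the characteristic, and we determine all the ways in which it
can depend on it. The sets of characteristics that occur are exactly the
finite sets of primes and the cofinite sets containing zero. More
generally, for every finite system of polynomial equations over $\Z$ there
is a symmetric numerical semigroup which is Weierstrass over an infinite
field $K$ if and only if the system has a solution in $K$. The tool is a
version of semigroup gluing which records line bundles on a curve together
with their tensor products.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the role of the ground field in the problem of
Hurwitz \cite{hurwitz}, which asks which numerical semigroups are
Weierstrass semigroups of points on smooth curves. Buchweitz
\cite{buchweitz} found the first semigroups which are not. Torres
\cite{torres}, using an observation of St\"ohr, obtained symmetric ones by
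showing that certain semigroups force a curve to be a double cover. We
extend this method to towers of double covers by twisting the gluing of
Rosales \cite{rosales}. A twisted gluing turns out to be Weierstrass
exactly when a curve of smaller genus carries line bundles whose products
have prescribed pole orders. We then use these line bundles to encode
arbitrary configurations of points in the plane.

The problem that we settle is the following.

\begin{quotation}
\textit{Question}. Does the answer to the problem of Hurwitz depend on the
characteristic? If so, what can the set of characteristics in which a given
semigroup is Weierstrass be?
\end{quotation}

It has been known since Schmidt \cite{schmidt} that in positive
characteristic the general point of a curve can have an unexpected
semigroup. This does not answer the question, since the same semigroup may
occur in characteristic zero at a special point. The obstruction of
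Buchweitz counts pluricanonical forms and is the same in all
characteristics. We know of no earlier semigroup which was shown to be
Weierstrass in one characteristic and not in another.

Corollary \ref{char} answers both parts of the question. The answer is the
same as for the characteristic sets of matroids \cite{kahn}. We deduce it
from Corollary \ref{universal}, which says that the problem of Hurwitz can
express the solvability of any system of polynomial equations over $\Z$.
Apart from standard algebraic geometry, the only result that these
corollaries need is the universality theorem of Mn\"ev \cite{mnev}, in the
form proved by Lafforgue \cite{lafforgue}. The idea of transporting that
theorem to other moduli problems was developed by Vakil \cite{vakil}, and
Cartwright \cite{cartwright} applied it to the lifting of divisors from
graphs to curves. Examples \ref{elliptic} and \ref{fano} do not depend on
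it.

We now fix the terminology. A \textit{numerical semigroup} is a submonoid
$\Gamma$ of $\N=\{0,1,\dots\}$ with finite complement. Its \textit{genus}
is $|\N\setminus\Gamma|$, and its \textit{multiplicity} is its least
positive element. It is \textit{symmetric} if there is an integer $F$ such
that, for every $a\in\Z$, exactly one of $a$ and $F-a$ lies in $\Gamma$. We
write $[k]=\{1,\dots,k\}$.

Throughout, $K$ is an infinite field. A \textit{pointed curve} $(C,P)$ is a
smooth, projective, geometrically connected curve over $K$ with a
$K$-rational point. For a line bundle $L$ of degree $0$ on $C$, let $E(L)$
be the set of pole orders at $P$ of the nonzero sections of $L$ over
$C\setminus P$. Thus
\[
h^0(L(aP))=|\{e\in E(L): e\le a\}|\qquad(a\in\Z).
\]
If $C$ has genus $g$, then by Riemann--Roch $E(L)$ is a subset of $\N$
whose complement has $g$ elements. We have $0\in E(L)$ if and only if $L$
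is trivial, and $E(L)=g+\N$ if and only if $h^0(L((g-1)P))=0$. The set
$E(\cO_C)$ is the \textit{semigroup} of $(C,P)$. A numerical semigroup is
\textit{Weierstrass over $K$} if it arises in this way. Its
\textit{characteristic set} consists of the characteristics of the
algebraically closed fields over which it is Weierstrass.

\section{Twisted Gluing of Semigroups and Double Covers}

We begin with the simplest gluing. If $q\in\Gamma$ is odd and is not a
minimal generator, then $2\Gamma\cup(q+2\Gamma)$ is a gluing of $\Gamma$
and $\N$ in the sense of \cite{rosales}. Replacing the second copy of
$\Gamma$ by an ideal gives the numerical duplication of D'Anna and
Strazzanti \cite{ds}. The following definition performs $k$ such steps at
once.

\begin{definition}\label{twisted}
Let $\Gamma$ be a numerical semigroup of genus $g$ and multiplicity $m$. A
\textit{$\Gamma$-system} is a family $(E_I)_{I\subseteq[k]}$ of subsets of
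$\N$ such that $E_\emptyset=\Gamma$, $|\N\setminus E_I|=g$ for all $I$, and
\[
E_I+E_J\subseteq E_{I\cup J}\quad\text{whenever } I\cap J=\emptyset.
\]
Put $c=2g+m$, $N=2^k$ and
\[
q_i=8^ic+1,\qquad b_i=2^{k-i}q_i=N(4^ic+2^{-i}),\qquad
b_I=\sum_{i\in I}b_i .
\]
The \textit{twisted gluing} of the system is
\[
S=\bigcup_{I\subseteq[k]}(b_I+NE_I).
\]
\end{definition}

\begin{remark}\label{separated}
The fractional part of $b_I/N$ is $\sum_{i\in I}2^{-i}$. Hence the $b_I$
form a complete system of residues modulo $N$, and $S\cap N\Z=N\Gamma$. The
sums $\sum_{i\in I}4^i$ are distinct multiples of $4$, so
\begin{equation}\label{gap}
|b_I-b_J|>N(4c-1)>2Nc\qquad(I\ne J).
\end{equation}
Moreover, $E_I$ contains every integer $a\ge 2g$. Indeed, let
$a\in\N\setminus E_I$. Since $E_I+\Gamma\subseteq E_I$, we have
$a-\gamma\in\N\setminus E_I$ for all $\gamma\in\Gamma$ with $\gamma\le a$.
There are at least $a+1-g$ such $\gamma$, so $a+1-g\le g$.
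\end{remark}

\begin{remark}
The set $S$ is a numerical semigroup. It contains $0$ and has finite
complement. For disjoint $I,J$, the sum of $b_I+NE_I$ and $b_J+NE_J$ lies
in $S$ by definition. Suppose that $I\cap J\neq\emptyset$. In the sum
$b_I+b_J$, repeatedly replace $2b_i$ by $b_{i-1}$ for $i\ge2$, and $2b_1$
by $0$, until no index is repeated. Each step lowers the sum by a multiple
of $N$ which is at least $Nc$. Thus $b_I+b_J=b_H+Nt$ for some
$H\subseteq[k]$ and some integer $t\ge c$, and $t+\N\subseteq E_H$ by
Remark \ref{separated}.
\end{remark}

Twisted gluings have an exact geometric meaning.

\begin{theorem}\label{main1}
Let $S$ be the twisted gluing of a $\Gamma$-system $(E_I)_{I\subseteq[k]}$.
Then $S$ is Weierstrass over $K$ if and only if there are a pointed curve
$(C,P)$ over $K$ with semigroup $\Gamma$ and line bundles $L_1,\dots,L_k$
of degree $0$ on $C$ such that
\[
E\Bigl(\bigotimes_{i\in I}L_i\Bigr)=E_I\qquad\text{for all }I\subseteq[k].
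\]
\end{theorem}

For the proof we need double covers in every characteristic. Their use for
realizing semigroups is well established; see for instance \cite{ko}.

\begin{lemma}\label{cover}
Let $(Y,Q)$ be a pointed curve of genus $h$, let $L'$ be a line bundle of
degree $0$ on $Y$, and let $q\ge4h+3$ be odd. There are a pointed curve
$(Y',Q')$ of genus $2h+(q-1)/2$ and a double cover $\varphi:Y'\to Y$ such
that
\[
E(\varphi^*L)=2E(L)\cup\bigl(q+2E(L\otimes L')\bigr)
\]
for every line bundle $L$ of degree $0$ on $Y$.
\end{lemma}

\begin{proof}
Put $\ell=(q+1)/2\ge2h+2$ and $D=(L')^{-1}(\ell Q)$. The bundles $D$,
$D(-Q)$ and $D^2(-Q)$ are very ample. Since $K$ is infinite, Bertini's
theorem allows us to choose $\alpha\in H^0(D)$ and $\beta\in H^0(D^2)$ as
follows, zeros being taken over $\overline K$. If the characteristic is not
$2$, let $\alpha=0$ and let $\beta$ have simple zeros, one of them at $Q$.
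In characteristic $2$, let $\alpha$ have simple zeros, one of them at $Q$,
and let $\beta=\alpha\alpha'$, where $\alpha'\in H^0(D)$ has no zero in
common with $\alpha$.

Let $Y'$ be the curve $z^2+\alpha z=\beta$ in the total space of $D$. It is
finite and flat over $Y$, with $\varphi_*\cO_{Y'}=\cO_Y\oplus D^{-1}$. At
each geometric point of $Y$, either the discriminant $\alpha^2+4\beta$ is a
unit or the equation is Eisenstein. Hence $Y'$ is smooth. The equation is
Eisenstein at $Q$, so there is a single point $Q'$ above $Q$. It is
rational, and the fibre coordinate $z$ is a uniformizer there. Every
geometric component of $Y'$ meets this fibre, so $Y'$ is geometrically
connected.

The sections of $\varphi^*L$ over $Y'\setminus Q'$ form the space
\[
H^0(Y\setminus Q,L)\oplus H^0(Y\setminus Q,L\otimes L'(-\ell Q)).
\]
A section of $L$ with pole order $e$ at $Q$ has pole order $2e$ at $Q'$. A
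section of $L\otimes L'$ with pole order $e$ gives an element of the second
summand with pole order $2(e+\ell)-1=2e+q$. The two kinds of orders have
different parities, which proves the formula. The genus is found by
counting the elements of $\N$ missing from the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose first that $(C,P)$ and the $L_i$ are given, and write
$L_I=\bigotimes_{i\in I}L_i$. Starting with $X_0=C$, we construct pointed
curves $X_i$ of genus $h_i\le8^ic$ with maps $\pi_i:X_i\to C$. Given
$X_{i-1}$, we have $q_i\ge4h_{i-1}+3$, so Lemma \ref{cover} applies with
$q=q_i$ and $L'=\pi_{i-1}^*L_i$. It gives a curve $X_i$ of genus
$h_i=2h_{i-1}+8^ic/2\le8^ic$. By induction,
\[
E(\pi_i^*L)=\bigcup_{I\subseteq[i]}
\Bigl(\sum_{j\in I}2^{i-j}q_j+2^iE(L\otimes L_I)\Bigr)
\]
for every $L$ of degree $0$ on $C$. For $i=k$ and $L=\cO_C$, this says that
$X_k$ has semigroup $S$.

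Conversely, let $(X,Q)$ be any pointed curve with semigroup $S$. Let
$B=H^0(X\setminus Q,\cO_X)$, and let $\rho$ denote the pole order at $Q$.
We recover $C$ and the line bundles from a filtration of $B$.

\smallskip
\noindent\textit{The filtration.}
Choose $x\in B$ with $\rho(x)=Nm$. Let $W_I$ consist of the least elements
of $E_I$ in the $m$ residue classes modulo $m$. By Remark \ref{separated},
these are smaller than $c$. For $w\in W_I$, choose $u_{I,w}\in B$ with
$\rho(u_{I,w})=b_I+Nw$, taking $u_{\emptyset,0}=1$. The functions
$x^ju_{I,w}$, $j\ge0$, attain each pole order in $S$ exactly once.
Therefore they form a $K$-basis of $B$, and
\[
B=\bigoplus_IU_I,\qquad\text{where }\ U_I=\bigoplus_{w\in W_I}K[x]u_{I,w}.
\]
The pole orders of the nonzero elements of $U_I$ form the set $b_I+NE_I$.
These sets lie in different classes modulo $N$, so the pole order of a
nonzero $f\in B$ is the largest pole order of its components. In
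particular:
\begin{itemize}
\item[(a)] if $\rho(f)<b_I$, then the component of $f$ in $U_I$ is zero;
\item[(b)] if $\rho(f)\equiv b_I\pmod N$, then this component has pole
order $\rho(f)$.
\end{itemize}
Applying (a) to the products $u_{I,w}u_{J,w'}$ and using $K[x]$-linearity,
we get, for all $I$ and $J$,
\[
U_IU_J\subseteq\bigoplus_{b_H<b_I+b_J+2Nc}U_H .
\]
Put $M_I=\bigoplus_{b_H\le b_I}U_H$ and $M_I'=\bigoplus_{b_H<b_I}U_H$. If
$I\cap J=\emptyset$, then $b_I+b_J=b_{I\cup J}$, and \eqref{gap} gives
\begin{equation}\label{mult}
M_IM_J\subseteq M_{I\cup J},\qquad M_I'M_J\subseteq M'_{I\cup J}.
\end{equation}
Taking $J=\emptyset$, we see that $A=M_\emptyset$ is a subring of $B$ and
that $M_I$ and $M_I'$ are $A$-modules.

\smallskip
\noindent\textit{The curve.}
Let $F$ be the fraction field of $A$. The pole orders in $A$ form
$N\Gamma$, so $\rho(F^\times)=N\Z$. A nonzero $f\in B\cap F$ therefore has
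$\rho(f)\in S\cap N\Z=N\Gamma$, and we can cancel its leading term with an
element of $A$. By induction on $\rho(f)$ we get $B\cap F=A$. Since $B$ is
normal, so is $A$. The same argument over $\overline K$, with the same
basis, shows that $A\otimes_K\overline K$ is a normal domain. Hence
$\Spec A$ is a smooth and geometrically integral curve.

Let $C$ be the normal projective curve with function field $F$, and let $P$
be the image of $Q$. The only pole of $x$ on $C$ is $P$, and $A$ is the
integral closure of $K[x]$ in $F$. Thus $\Spec A=C\setminus P$. The point
$P$ is rational and regular, hence smooth. The pole order at $P$ is
$\rho/N$, so $(C,P)$ is a pointed curve with semigroup $\Gamma$.

\smallskip
\noindent\textit{The line bundles.}
Let $V_I=M_I/M_I'$. A nonzero $v\in V_I$ has a unique representative
$u\in U_I$, and we put $\nu_I(v)=(\rho(u)-b_I)/N$. The values of $\nu_I$
form $E_I$. For disjoint $I,J$, the inclusions \eqref{mult} give an
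$A$-bilinear product $V_I\times V_J\to V_{I\cup J}$. By (b), a product of
nonzero elements is nonzero, and
\begin{equation}\label{additive}
\nu_{I\cup J}(vv')=\nu_I(v)+\nu_J(v').
\end{equation}
The case $J=\emptyset$ shows that $V_I$ is a torsion-free $A$-module. Both
$V_I$ and $A$ are free of rank $m$ over $K[x]$, so $V_I$ is an invertible
$A$-module. The same case of \eqref{additive} shows that $V_I$ extends to a
line bundle $\mathcal L_I$ on $C$ for which $\nu_I$ is the pole order at
$P$. For large $a$ we then have $h^0(\mathcal L_I(aP))=a+1-g$. Hence
$\mathcal L_I$ has degree $0$, and $E(\mathcal L_I)=E_I$.

By \eqref{additive}, the product extends over $P$ to a nonzero morphism
$\mathcal L_I\otimes\mathcal L_J\to\mathcal L_{I\cup J}$. Both sides have
degree $0$, so it is an isomorphism. The bundles $L_i=\mathcal L_{\{i\}}$
therefore have the required property.
\end{proof}

\begin{example}\label{elliptic}
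Let $\Gamma=\langle2,3\rangle$ and $k=5$. In $(\Z/2)^2$ put
\[
v_1=v_2=(1,0),\qquad v_3=v_4=(0,1),\qquad v_5=(1,1).
\]
Let $E_I=\Gamma$ if $\sum_{i\in I}v_i=0$, and $E_I=1+\N$ otherwise. This is
a $\Gamma$-system, because $2+\N\subseteq\Gamma$. Its twisted gluing $S$
has multiplicity $64$. By Theorem \ref{main1}, $S$ is Weierstrass if and
only if some elliptic curve has line bundles $L_1,\dots,L_5$ of degree $0$
such that $\bigotimes_{i\in I}L_i$ is trivial exactly when
$\sum_{i\in I}v_i=0$.

The sets $\{1,3,5\}$, $\{2,3,5\}$ and $\{1,4,5\}$ force $L_1\cong L_2$ and
$L_3\cong L_4$. The sets $\{1,2\}$ and $\{3,4\}$ then force $L_1^2$ and
$L_3^2$ to be trivial, while $L_1$, $L_3$ and $L_1\otimes L_3$ are not. So
the Picard group contains $(\Z/2)^2$. Conversely, such a subgroup provides
the $L_i$. It follows that $S$ is Weierstrass over an algebraically closed
field if and only if the characteristic is not $2$.
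\end{example}

This already answers the first part of the question. To find semigroups
which occur only in positive characteristic, we replace the elliptic curve
by a plane curve of high degree.

\section{Weierstrass Semigroups with Prescribed Characteristic Sets}

In this section we show that twisted gluings can express collinearity. A
\textit{configuration} on $[n]$, $n\ge1$, is a set $\cT$ of three-element
subsets of $[n]$. It is \textit{realizable over $K$} if there are distinct
points $Q_1,\dots,Q_n\in\mathbb P^2(K)$ such that three of them are
collinear exactly when their indices form a member of $\cT$. Since $K$ is
infinite, we may equally take the points in the affine plane.

We attach a semigroup to $\cT$ as follows. Put
\[
s=3n,\qquad d=s+2,\qquad k=s+5,\qquad \Gamma=\langle d-1,d\rangle.
\]
Then $\Gamma$ has genus $g=(d-1)(d-2)/2$, its largest gap is $2g-1$, and
its first elements are $0,d-1,d,2d-2$. Let $\cT^+$ be the configuration on
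$[s]$ obtained by adding to $\cT$ the triples $\{i,n+i,2n+i\}$ for
$i\in[n]$.

Call $I\subseteq[k]$ \textit{special} if $|I|=4$ and $k\in I$. For a
special $I$, let $Z=I\cap[s]$ and $r=|Z|$, and put
\[
E_I=(\Gamma\setminus\Delta_I)-r,\qquad
\Delta_I=
\begin{cases}
\emptyset & \text{if } r=0,\\
\{0\} & \text{if } r=1,\\
\{0,d-1\} & \text{if } r=2,\\
\{0,d-1,d\} & \text{if } r=3,\ Z\notin\cT^+,\\
\{0,d-1,2d-2\} & \text{if } r=3,\ Z\in\cT^+.
\end{cases}
\]
Put $E_\emptyset=\Gamma$, and $E_I=g+\N$ for all the remaining $I$.

This is a $\Gamma$-system. Each $E_I$ is a subset of $\N$ which misses $g$
elements and is stable under adding $\Gamma$. Now let $I,J$ be disjoint and
nonempty. At most one of them is special, so $E_I+E_J\subseteq g+\N$, which
suffices if $I\cup J$ is not special. If $I\cup J$ is special, then neither
$I$ nor $J$ is, and $E_I+E_J=2g+\N\subseteq E_{I\cup J}$ by the counting
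argument of Remark \ref{separated}. We denote the twisted gluing of this
system by $S(\cT)$.

\begin{theorem}\label{main2}
The semigroup $S(\cT)$ is Weierstrass over $K$ if and only if $\cT$ is
realizable over $K$.
\end{theorem}

We first explain the choice of the $E_I$. Let $(C,P)$ have semigroup
$\Gamma$, and let $x,y$ be regular functions on $C\setminus P$ with pole
orders $d-1,d$. They generate the coordinate ring of $C\setminus P$, so
they embed $C\setminus P$ in the affine plane. The functions of pole order
at most $d$ are the linear combinations of $1,x,y$. If $D$ is a sum of $r$
distinct rational points of $C\setminus P$, then
\begin{equation}\label{delta}
E(\cO_C(rP-D))=(\Gamma\setminus\Delta(D))-r,
\end{equation}
where $\Delta(D)$ consists of the elements of $\Gamma$ which are not pole
orders of regular functions on $C\setminus P$ vanishing on $D$. Counting
missing elements in \eqref{delta} gives $|\Delta(D)|=r$.

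\begin{lemma}\label{plane}
In this situation, the following hold.
\begin{itemize}
\item[(a)] If $r=3$, the points of $D$ are collinear if and only if
$\Delta(D)\ne\{0,d-1,d\}$.
\item[(b)] Suppose that the points of $D$ have distinct $x$-coordinates.
Then $\Delta(D)$ is $\{0\}$ for one point, $\{0,d-1\}$ for two points, and
$\{0,d-1,2d-2\}$ for three collinear points.
\item[(c)] If $L$ has degree $0$ and $E(L)=(\Gamma\setminus\{0\})-1$, then
$L\cong\cO_C(P-Q)$ for a rational point $Q\neq P$.
\end{itemize}
\end{lemma}

\begin{proof}
The points are collinear exactly when a nonzero function of pole order at
most $d$ vanishes on them. This gives (a).

For (b), it suffices to show that the listed numbers belong to $\Delta(D)$.
This is clear for $0$ and $d-1$. A function of pole order $2d-2$ is a
nonzero multiple of $x^2$ plus a combination of $1,x,y$. Its restriction to
a non-vertical line has degree two in $x$, and so cannot have three zeros.

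For (c), note that $h^0(\cO_C((2g-2)P))=g$, because $2g-1$ is the largest
gap. Thus $\omega_C\cong\cO_C((2g-2)P)$. The hypothesis gives
$h^0(L((2g-3)P))=g-1$, and Riemann--Roch yields $h^0(L^{-1}(P))=1$. Hence
$L^{-1}(P)\cong\cO_C(Q)$ for a rational point $Q$. Since $0\notin E(L)$, we
have $Q\neq P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $S(\cT)$ is Weierstrass over $K$. Let $(C,P)$ and
$L_1,\dots,L_k$ be given by Theorem \ref{main1}, and write
$L_I=\bigotimes_{i\in I}L_i$. The special sets with $r=0$ show that the
product of $L_k$ with any three of $L_{s+1},\dots,L_{s+4}$ is trivial.
Hence these four bundles are isomorphic to a single bundle $G$, and
$L_k\cong G^{-3}$. For $i\in[s]$, apply Lemma \ref{plane}(c) to $L_I$ with
$I=\{i,s+1,s+2,k\}$. This gives a rational point $Q_i\ne P$ with
$L_i\cong G(P-Q_i)$. For every three-element set $Z\subseteq[s]$ we obtain
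\[
E\Bigl(\cO_C\Bigl(3P-\sum_{i\in Z}Q_i\Bigr)\Bigr)=E_{Z\cup\{k\}}.
\]
If $i,j\in[n]$ are distinct, then $\{i,n+i,2n+i\}$ is in $\cT^+$ and
$\{j,n+i,2n+i\}$ is not. The two corresponding sets $E_{Z\cup\{k\}}$
differ, so $Q_i\ne Q_j$. By \eqref{delta} and Lemma \ref{plane}(a), the
points $Q_1,\dots,Q_n$ realize $\cT$.

Conversely, let $Q_1,\dots,Q_n\in K^2$ realize $\cT$. For $i=1,\dots,n$ in
turn, take a line through $Q_i$ containing no other point chosen so far. On
it choose distinct points $Q_{n+i}$ and $Q_{2n+i}$ outside all lines
joining two earlier points. This realizes $\cT^+$. After a linear change of
coordinates, the $Q_i$ have distinct $x$-coordinates.

\smallskip
\noindent\textit{Curves through the points.}
Let $\Lambda$ be the space of polynomials in $x,y$ of degree at most
$d-1=s+1$ which vanish at $Q_1,\dots,Q_s$. Its dimension is at least
$d(d+1)/2-s\ge g$. Consider the affine space
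\[
\mathcal V=x^2\prod_{i=1}^s(x-x(Q_i))+\Lambda .
\]
Let $p$ be a point of the plane over $\overline K$, with maximal ideal
$\mathfrak m_p$. Take a product of linear polynomials, one vanishing at
each $Q_i\ne p$ and none vanishing at $p$, and multiply it by polynomials
of degree at most one. This shows that the image of
$\Lambda\otimes\overline K$ in $\overline K[x,y]/\mathfrak m_p^2$ is
everything if $p$ is not one of the $Q_i$, and is
$\mathfrak m_p/\mathfrak m_p^2$ if it is. Thus a singularity at $p$ imposes
three independent conditions on $f\in\mathcal V$ in the first case and two
in the second. By a dimension count, the affine curve $f=0$ is smooth for
general $f$. Also, $y\prod_i(y-y(Q_i))\in\Lambda$, so the coefficient of
$y^{d-1}$ in a general $f$ is nonzero. Let $\mathcal V^\circ$ be a dense
open set, defined over $K$, on which both properties hold.

For $f\in\mathcal V^\circ$, the part of degree $d$ is $x^d$. So the
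projective closure $C_f$ meets the line at infinity only at $P=[0:1:0]$. It
is smooth there, and $x,y$ have poles of orders $d-1,d$. Being a smooth
plane curve of degree $d$, it is geometrically irreducible of genus $g$.
Hence $(C_f,P)$ has semigroup $\Gamma$.

\smallskip
\noindent\textit{The line bundles.}
Put $Q_{s+1}=\dots=Q_{s+4}=P$. For a line bundle $G$ of degree $0$ on
$C_f$, define
\[
L_i=G(P-Q_i)\quad(i<k),\qquad L_k=G^{-3}.
\]
The exponent of $G$ in $L_I$ is $|I|$ if $k\notin I$, and $|I|-4$ if
$k\in I$. If $I$ is special, then $G$ cancels, and $E(L_I)=E_I$ by
\eqref{delta} and Lemma \ref{plane}. It remains to choose $f$ and $G$ over
$K$ so that
\begin{equation}\label{general}
h^0(L_I((g-1)P))=0\quad\text{for all nonempty $I$ which are not special.}
\end{equation}
For these $I$ the exponent of $G$ is nonzero. In every characteristic,
multiplication by a nonzero integer is surjective on the Jacobian, and the
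effective classes form a proper closed subset of
$\operatorname{Pic}^{g-1}$. So, for each $f$, condition \eqref{general}
holds on a dense open subset of the Jacobian of $C_f$. If $K$ is
algebraically closed, this provides the required $f$ and $G$.

For an arbitrary infinite $K$, let $\mathcal Y$ be the variety of tuples
$(f,R_1,\dots,R_g)$ with $f\in\mathcal V^\circ$ and
$R_j\in C_f\setminus P$, and take $G=\cO(R_1+\dots+R_g-gP)$. The variety
$\mathcal Y$ is geometrically irreducible, since it is smooth over
$\mathcal V^\circ$ with geometrically irreducible fibres. For fixed $f$
these $G$ are dense in the Jacobian. By semicontinuity, \eqref{general}
therefore defines a dense open subset of $\mathcal Y$.

The tuples for which $R_1,\dots,R_g$ impose independent conditions on
$\Lambda$ form a second open subset. It is nonempty, because
$\dim\Lambda\ge g$ and no nonzero element of $\Lambda$ vanishes on $C_f$.
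Projection to $(R_1,\dots,R_g)$ identifies it with an open part of a bundle
of affine spaces over an open subset of $\mathbb A^{2g}$. Hence
$\mathcal Y$ is rational over $K$, and its $K$-points are dense. One of
them satisfies \eqref{general}, and Theorem \ref{main1} shows that $S(\cT)$
is Weierstrass over $K$.
\end{proof}

\begin{example}\label{fano}
Let $\cT$ consist of the seven lines of the Fano plane. This configuration
is realizable over $K$ if and only if $K$ has characteristic $2$. So
$S(\cT)$, a twisted gluing over $\langle22,23\rangle$, is a Weierstrass
semigroup in characteristic $2$ and in no other characteristic. In
particular, it occurs on no compact Riemann surface.
\end{example}

To pass from configurations to arbitrary equations, we use the universality
theorem \cite[Th\'eor\`eme I.14]{lafforgue}. It states that, for every
affine scheme $\Sigma$ of finite type over $\Z$, there is a matroid of rank
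three whose space of realizations in $\mathbb P^2$, modulo projective
transformations, is isomorphic to an open subscheme of some
$\Sigma\times\mathbb A^t$ which surjects onto $\Sigma$. A nonempty open
subset of $\mathbb A^t_K$ has a $K$-point. So, after discarding repeated
points, we get a configuration which is realizable over an infinite field
$K$ if and only if $\Sigma(K)\ne\emptyset$.

\begin{corollary}\label{universal}
For every affine scheme $\Sigma$ of finite type over $\Z$, there is a
symmetric numerical semigroup $S$ such that, for every infinite field $K$,
\[
S\text{ is Weierstrass over }K\quad\Longleftrightarrow\quad
\Sigma(K)\neq\emptyset .
\]
\end{corollary}

\begin{proof}
The universality theorem and Theorem \ref{main2} give a semigroup $S_0$
satisfying the equivalence. We make it symmetric by a construction of the
kind used in \cite{torres}. Let $h$ be the genus of $S_0$, and put
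\[
E=\{2h-1-a: a\in\Z\setminus S_0\}.
\]
The pair $E_\emptyset=S_0$, $E_{\{1\}}=E$ is an $S_0$-system, with twisted
gluing $S=2S_0\cup(q_1+2E)$. For the odd number $F=q_1+4h-2$ and any
$a\in\Z$, we have $2a\in S$ if and only if $F-2a\notin S$. Thus $S$ is
symmetric. On any pointed curve $(C,P)$ with semigroup $S_0$, Riemann--Roch
gives $E(\omega_C(-(2h-2)P))=E$. By Theorem \ref{main1}, $S$ is Weierstrass
over $K$ if and only if $S_0$ is.
\end{proof}

\begin{remark}
The field matters even in characteristic zero. Take
$\Sigma=\Spec\Z[T]/(f)$ with $f$ monic and irreducible. We obtain a
semigroup which is Weierstrass over a subfield of $\mathbb C$ exactly when
that subfield contains a root of $f$. For $f=T^2+1$, it is Weierstrass over
$\mathbb C$ and not over $\mathbb R$. Also, $S(\cT)$ is computable from
$\cT$. Hence, by Theorem \ref{main2} and the reduction of Diophantine
equations to point configurations in \cite{sturmfels}, an algorithm
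recognizing the semigroups which are Weierstrass over $\mathbb Q$ would
solve Hilbert's tenth problem over $\mathbb Q$.
\end{remark}

\begin{corollary}\label{char}
A subset of $\{0\}\cup\{\text{primes}\}$ is the characteristic set of a
numerical semigroup if and only if it is

a) a finite set not containing $0$, or

b) a cofinite set containing $0$.

\noindent Each of these sets is the characteristic set of a symmetric
numerical semigroup.
\end{corollary}

\begin{proof}
Let $a$ be the product of the primes in the set in case a), and of the
primes outside it in case b). Apply Corollary \ref{universal} to
$\Spec\Z/(a)$ and to $\Spec\Z[1/a]$, respectively.

Conversely, let $S$ have genus $g$. Every pointed curve $(C,P)$ of genus
$g$ is embedded in $\mathbb P^{g+1}$ by $|(2g+1)P|$. Using the Hilbert
scheme, we see that all these pointed curves occur as fibres of one smooth
projective family with a section, over a scheme of finite type over $\Z$.
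The numbers $h^0(\cO_C(jP))$ for $0\le j\le2g$ determine the semigroup and
are upper semicontinuous. So the locus where the semigroup equals $S$ is
locally closed. Its image in $\Spec\Z$ is the characteristic set of $S$,
and is constructible by Chevalley's theorem. The constructible subsets of
$\Spec\Z$ are exactly those in a) and b).
\end{proof}

\end{document}
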